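\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\swapnumbers
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{remark}[subsection]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
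\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\spt}{spt}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Density property of homogeneous spaces]{Density property of homogeneous spaces:\\ the case of tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for every $n$, each holomorphic automorphism of $(\C^*)^n$ preserves the Haar form up to sign. Consequently an affine homogeneous space of a linear algebraic group has the density property if and only if it is neither a line nor a torus. The key estimate is a bound of Koebe type for the Jacobian of a Runge embedding of a ball into a torus. It comes from special Lagrangian cycles, which we construct by truncating sheaves.
\end{abstract}

\maketitle

\section{Introduction}

The Anders\'en--Lempert theory \cite{AL} extends from Euclidean spaces to the Stein manifolds with the following property, introduced by Varolin \cite{V}.

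\begin{definition}
A complex manifold has the \emph{density property} if its complete holomorphic vector fields generate a dense Lie subalgebra of the algebra of all holomorphic vector fields. A smooth affine variety has the \emph{algebraic density property} if its complete algebraic vector fields generate the Lie algebra of all algebraic vector fields.
\end{definition}

The second property implies the first. Donzelli, Dvorsky and Kaliman \cite{DDK} established it, with a short list of exceptions, for the spaces $G/R$ where $G$ is linear algebraic and $R$ is reductive. Kaliman and Kutzschebauch \cite{KK2} extended this to all affine homogeneous spaces other than the line and the tori. The line has neither property. Anders\'en \cite{An} showed that complete \emph{algebraic} vector fields on $(\C^*)^n$ preserve the Haar form $dz_1\wedge\dots\wedge dz_n/z_1\cdots z_n$. Whether tori of higher dimension have the density property is the case left undecided in \cite{DDK}; see also the surveys \cite{KK1,FK}. We decide it in all dimensions.

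\medskip
\noindent\textbf{Main Theorem.} \emph{{\rm(1)} For every $n\geq1$, each holomorphic automorphism of $(\C^*)^n$ preserves the Haar form up to sign.}

\emph{{\rm(2)} A connected affine homogeneous space of a linear algebraic group, of positive dimension, has the density property if and only if it is isomorphic neither to $\C$ nor to a torus. In particular, for these spaces the density property and the algebraic density property are equivalent.}
\medskip

No growth condition is imposed on the automorphisms. The Main Theorem follows from a local estimate. Identify $(\C^*)^n$ with $\C^n/\Z^n$ and put $\omega=d\zeta_1\wedge\dots\wedge d\zeta_n$, where $\zeta=q+ip$.

\begin{theorem}\label{koebe}
There is a constant $C_n$ with the following property. If $\Phi$ is an injective holomorphic map from the unit ball of $\C^n$ onto a Runge domain in $\C^n/\Z^n$, then $|\det\Phi'(0)|\leq C_n$.
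\end{theorem}

The proof is modelled on Gromov's proof of non-squeezing \cite{Gr}. The Runge property gives a K\"ahler form on the torus that is flat on a large part of the embedded ball. The role of holomorphic curves is played by the following cycles.

\begin{theorem}\label{cycles}
Let $\kappa$ be a K\"ahler form on $\C^n/\Z^n$ that differs from $\kappa_0=\sum dq_j\wedge dp_j$ by the differential of a compactly supported form. Then every point lies in the support of a compact integral $n$-cycle, homologous to $\R^n/\Z^n$, on whose oriented tangent planes $\kappa=0$ and $\omega>0$.
\end{theorem}

Such special Lagrangian cycles \cite{HL} are predicted by the picture of Thomas and Yau \cite{TY}. See \cite{Li} for a variational approach by almost calibrated currents, and \cite{HKKP} for a categorical framework. We obtain them by solving obstacle problems in Tamarkin's category of sheaves \cite{Ta}. These problems have solutions for formal reasons, and the work is to show that the solutions have finite mass. For a flat metric we do this by an induction on the dimension, suggested by Liu's construction of stability conditions on products \cite{Liu}. We then change the metric in steps of fixed size, in the spirit of Bridgeland's deformation theorem \cite{Br}.

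Section 2 collects the facts about sheaves that we need. Section 3 contains the mass estimates, and Section 4 the proof of Theorem \ref{cycles}. Theorem \ref{koebe} and the Main Theorem are deduced in Section 5. A structure theorem for sheaves of finite mass is proved in the Appendix.

\section{Preliminaries}

Let $M$ be the quotient of $\R^n$ by a lattice in $\Q^n$. Put $X=M\times\R^n$, with coordinates $(q,p)$ and the forms $\kappa_0$, $\omega$. Give $\hat X=X\times\R$ the contact form $dt-p\,dq$. For currents we use \cite{Fe}.

\subsection{Phases}
A \emph{graded plane} at a point of $\hat X$ is an element $P$ of the universal cover of the Lagrangian Grassmannian of $\kappa_0$ (for $n=0$, an integer). It is oriented. The generator $P\mapsto P[1]$ of the deck group reverses the orientation.

A \emph{phase form} is a smooth complex $n$-form $\Omega$ on $X$ that has constant coefficients for large $|p|$ and is, at every point, a nonzero $(n,0)$-form for a complex structure compatible with $\kappa_0$. It comes with a continuous choice of the \emph{phase} $\theta(P)=\arg\Omega(P)$, and $\theta(P[1])=\theta(P)+\pi$. The graph of a symmetric matrix is graded by deforming the matrix to zero. For $\Omega=\omega$ its phase is $\sum\arctan\lambda_j$, where $\lambda_j$ are the eigenvalues. For a constant phase form, the phase does not decrease along the flow $(q,p)\mapsto(q-sBp,p)$ if $B\geq0$.

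\subsection{Sheaves}\label{sheaves}
We use the microlocal theory of \cite{KS,GS} for unbounded complexes, in the $\infty$-categorical setting \cite{RS}. Let $\cT(M)$ be the category of complexes $E$ of sheaves of $\Q$-vector spaces on $M\times\R$ with $E*\Q_{[0,\infty)}\simeq E$, where $*$ is convolution with proper supports.

For a function $u$ of $q$, let $T_u$ be the translation by $u$ in the variable $t$, and put $\one_u=\Q_{\{t\geq u\}}$. For $u\leq v$ put $\Q_{[u,v)}=\fib(\one_u\to\one_v)$. There are canonical maps $E\to T_NE$ for $N\geq0$. We call $E$ \emph{$N$-torsion} if this map vanishes. Covectors $\tau(dt-p\,dq)$ with $\tau>0$ are identified with points of $\hat X$. We write $\pi_!$ for the proper direct image to the $t$-line.

An object is \emph{$R$-Lipschitz} if its microsupport, off the zero section, lies in $\{\tau>0,\ |p|\leq R\}$. Then its stalk at $(q,t)$ is its complex of sections over the cone $\{t'\leq t-R|q'-q|\}$, so it maps to the stalks at all points of this cone. Convolution with $\one_{-R|q|}[n]$ is left adjoint to the inclusion of the $R$-Lipschitz objects. The same holds in a single variable $q_j$, with $[1]$ in place of $[n]$.

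Hamiltonian flows act on $\cT(M)$ \cite{GKS}. We need two explicit cases.

(a) For a symmetric matrix $B$, the \emph{shear} $q_B=q+Bp$, $t_B=t+\frac12p\cdot Bp$ acts by an equivalence $E\mapsto E^B$. In one variable it is convolution with $\one_{q^2/2B}$, shifted by $[1]$ if $B<0$.

(b) Let $H(p)=\max(|p|^2-R^2,0)^3$, with Legendre transform $H^*$. The flow $(q,p)\mapsto(q-s\nabla H,p)$ acts by the convolution $\phi^s$ with $\one_{-sH^*(q/s)}[n]$. There are natural maps $\mathrm{id}\to\phi^s\to\phi^{s'}$ for $0<s<s'$. They are isomorphisms on $R$-Lipschitz objects, and $\colim_s\phi^s$ is the left adjoint above.

\subsection{Barcodes}\label{bar}
A \emph{finite barcode} is an object of $\cT(\mathrm{pt})$ that is a finite sum of \emph{bars} $\Q_{[a,b)}[-j]$, with $-\infty<a<b\leq\infty$. Such a bar has an \emph{endpoint} $a$ of degree $j$ and, if $b<\infty$, an endpoint $b$ of degree $j+1$. The endpoints at a given $t$ count the cohomology of the microlocal stalk there, which is an exact functor.

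The stalk cohomology of $F\in\cT(\mathrm{pt})$ is a persistence module. Let $\mathrm b(F)$ be the supremum, over its finitely generated submodules, of the minimal number of generators. This number does not increase on subquotients. It is finite exactly when the module is a finite sum of interval modules, and then it counts them \cite{CB}.

We use the \emph{stability theorem} \cite{CSGO} in the following form. Suppose that maps $F\to T_\alpha F'$ and $F'\to T_\beta F$ compose to the canonical maps. Then the bars can be matched, apart from bars of length at most $\alpha+\beta$, so that matched endpoints satisfy $-\alpha\leq t'-t\leq\beta$. For $\alpha=\beta$ one says that $F$ and $F'$ are $\alpha$-interleaved. The restrictions $E_q$, $E_{q'}$ of an $R$-Lipschitz object are $R|q-q'|$-interleaved.

\subsection{Constructible objects}\label{constr}
Let $\cC$ be the class of $\R$-constructible Lipschitz objects with compact support. They are torsion. We recall three facts; see \cite[\S\S3.4, 7.5, 8.4]{KS}.

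(C1) At a generic point of its microsupport, and after a suitable shear, $K\in\cC$ is microlocally a finite sum of objects $\one_u[d]$. Each summand defines a graded plane, the tangent plane to the graph of $du$ shifted by $[d]$. We transport it back by the shear and call it a \emph{sheet} of $K$. The sheets of the middle term of a distinguished triangle are among those of the other two terms. Sheets are transported by the flows (a) and (b). The sheets of an external product are products of sheets. For all but finitely many $a$, the sheets of $K|_{q_n=a}$ are the reductions of those sheets of $K$ on which $dq_n\neq0$.

(C2) Suppose that the graph of $dv$ meets the microsupport of $K$ transversally at generic points. Then the endpoints of $\pi_!T_{-v}K$ correspond to the sheets $P$ at these points. The degree $j$ of such an endpoint satisfies, for every phase form,
\begin{equation}\label{index}
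0<\theta(P)+\pi j-\theta(\one_v)<n\pi .
\end{equation}
For $P$ given by $\one_u[d]$, the number $j+d$ is the Morse index of $u-v$.

(C3) For $K\in\cC$ and $E\in\cT(M)$, let $\langle K,E\rangle\in\cT(\mathrm{pt})$ be $\pi_!$ of their convolution in $t$. This functor of $E$ commutes with colimits, and $\langle K,E^B\rangle=\langle K^B,E\rangle$. There is $K^\vee\in\cC$ such that the families $\mathrm{RHom}(T_sK,E)$ and $\langle K^\vee,E\rangle_s$ are $\eps$-interleaved for every $\eps>0$, naturally in $E$. Indeed, up to a shift they are the costalks and the stalks of one Lipschitz sheaf, the convolution of $E$ with the reflected Verdier dual of $K$. If $v_1\leq v_2$ are semialgebraic $C^2$ functions that agree outside a ball, and $K=\Q_{[v_1,v_2)}$, then
\begin{equation}\label{lens}
\langle K^\vee,E\rangle_s=R\Gamma_c\big(\{s+v_1<t\leq s+v_2\};E\big).
\end{equation}

\subsection{Truncations}
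For a phase $\theta$ and $c\in\R$, let $\cU(\theta\geq c)$ consist of those $K\in\cC$ all of whose sheets satisfy $\theta\geq c$. More generally, let $\cU$ be an intersection of such classes, for phase forms that are constant on a common region $|p|\geq R$. It is closed under finite colimits, extensions and the translations $T_s$. Write $\cU\perp D$ if $\Hom(K,D)=0$ for all $K\in\cU$. Let $\cA$, or $\cA(\theta\geq c)$, be the class of filtered colimits of objects of $\cU$.

\begin{lemma}\label{trunc}
Every $G\in\cT(M)$ fits into a functorial triangle $\tau G\to G\to D$ with $\tau G\in\cA$ and $\cU\perp D$. The class $\cA$ is closed under colimits, extensions and retracts. The functor $\tau=\tau_{\cU}$ commutes with $T_s$ and preserves $N$-torsion objects and Lipschitz objects.
\end{lemma}

\begin{proof}
Let $\tau G$ be the colimit over the filtered category of all maps $A_i\to G$ with $A_i\in\cU$. Then $D=\colim\cone(A_i\to G)$. Take $K\in\cU$ and a map $K\to D$. By (C3) its restriction to $T_{-\eps}K$ factors through some $\cone(A_i\to G)$. The pull-back of $G$ along this map is an extension of $T_{-\eps}K$ by $A_i$, so it lies in $\cU$. Hence the restriction vanishes in $D$. Since $K=\colim T_{-1/m}K$, the Milnor sequence gives $\Hom(K,D)=0$.

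It follows that $\cA$ is the left orthogonal of the class $\{D:\cU\perp D\}$, and that $\tau$ is right adjoint to its inclusion. This proves all assertions but the last.

Let $G$ be $R$-Lipschitz, with $R$ large. The flow $\phi^s$ moves only points where the phase forms are constant, and $H$ is convex. So $\phi^s$ preserves $\cU$. Thus $\tau G\to G$ factors through the $R$-Lipschitz object $\colim\phi^s\tau G\in\cA$. By adjunction $\tau G$ is a retract of it.
\end{proof}

\section{Truncations of finite mass}

\begin{definition}
A \emph{frame} consists of a rational orthonormal basis of $\R^n$ and nonzero real numbers $\beta_1,\dots,\beta_n$. Its $2^n$ \emph{polarizations} are the matrices $B$ that are diagonal in this basis, with $j$-th entry $\beta_j$ or $-1/\beta_j$. A Lipschitz object $E$ has \emph{finite mass} in the frame if the $E^B_q$ are finite barcodes for almost all $q$ and
\[
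\|E\|=\sum_B\int_M\#\{\text{endpoints of }E^B_q\}\,dq<\infty .
\]
\end{definition}

These objects include $\cC$ and are closed under cones. Write $dq_B$ for the product of the differentials of the components of $q_B$. The identity
\begin{equation}\label{rot}
(1-i\beta)(dq+i\,dp)=d(q+\beta p)+i\,d(p-\beta q)
\end{equation}
in one variable shows that $\omega$ is a linear combination of the forms $dq_B$ of any frame. We postpone the proof of the next theorem to the Appendix.

\begin{theorem}\label{structure}
Let $E$ have finite mass in some frame. There are a set $\Lambda\subset\hat X$, covered by countably many $C^1$ Legendrian submanifolds, and integers $m_E(P)\geq0$, defined for the graded tangent planes $P$ at almost every point of $\Lambda$, with the following properties. Let $\mu_E$ be the measure on graded planes given by $m_E$ and the $n$-dimensional volume induced from $X$. Let $L(E)$ be the rectifiable current obtained by adding these planes with their orientations.

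{\rm(1)} Let $B$ be a polarization of any frame in which $E$ has finite mass. For almost all $q$, the endpoints of $E^B_q$ are the values of $t_B$ at the points of $\Lambda$ with $q_B=q$. A plane $P$ that the shear takes to a graph shifted by $[d]$ contributes $m_E(P)$ endpoints of degree $-d$.

{\rm(2)} For a triangle $E'\to E\to E''$ of such objects, $\mu_E\leq\mu_{E'}+\mu_{E''}$ and $L(E)=L(E')+L(E'')$.

{\rm(3)} If $E\in\cA(\theta\geq c)$, then $\theta\geq c$ holds $\mu_E$-almost everywhere. If $\cU(\theta\geq c)\perp E$, then $\theta\leq c+\pi$ holds $\mu_E$-almost everywhere.

{\rm(4)} If $E$ has finite mass in all frames and $\int e^{\delta|t|}d\mu_E<\infty$ for some $\delta>0$, then $\partial L(E)=0$.
\end{theorem}

We speak of \emph{the planes of $E$}, ignoring $\mu_E$-null sets, and we regard $\spt\mu_E$ as a subset of $\hat X$. By (1), the total mass of $\mu_E$ is comparable with $\|E\|$, with constants depending only on the frame. If $E$ is torsion, the two endpoints of each bar cancel in $\int_{L(E)}dq_B$. Hence
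\begin{equation}\label{zero}
\int_{L(E)}\omega=0\qquad\text{for torsion }E.
\end{equation}

The next lemma is the main estimate. It will serve both to raise the dimension and to deform the phase form.

\begin{lemma}\label{compare}
Let $\Omega$ be a phase form, let $a<b<a+\pi$, and let $\cU(\theta\geq b)\subset\cU\subset\cU(\theta\geq a)$. Let $\cF\supset\cC$ be a class of torsion objects of finite mass in a given frame. Suppose that $\cF$ is closed under shifts, cones and $\tau_{\cU}$, and that $\int_{L(E)}\Omega=0$ for all $E\in\cF$. Let $A\to G\to D$ be a triangle in which $G\in\cF$, $A$ is Lipschitz, $A\in\cA(\theta\geq a)$ and $\cU\perp D$. Then
\[
\|A\|\leq C\|G\|,
\]
where $C$ depends only on $\Omega$, $b-a$ and the frame.

Moreover, let $G$ be $N$-torsion. Then $A$ is a filtered colimit of objects $A_i$ such that $A_i\to A$ factors through an $N$-torsion object $\bar A_i\in\cF$. One has $\|\bar A_i\|\leq C\|G\|$, and the planes of $\bar A_i$ off $\spt\mu_G$ have phases in $[a,b]$.
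\end{lemma}

\begin{proof}
Write $A=\colim A_i$ with $A_i\in\cU(\theta\geq a)$. Put
\[
C_i=\cone(A_i\to G),\quad D_i=\cone(\tau_{\cU}C_i\to C_i),\quad \bar A_i=\fib(G\to D_i).
\]
These objects lie in $\cF$. The map $C_i\to D$ factors through $D_i$, so $A_i\to A$ factors through $\bar A_i$. The object $\bar A_i$ is an extension of $\tau_{\cU}C_i$ by $A_i$, so it lies in $\cA(\theta\geq a)$. As $a+\pi>b$, we get $\Hom(\bar A_i,T_ND_i[-1])=0$. Therefore $\bar A_i$ is $N$-torsion.

By Theorem \ref{structure}(3), $\bar A_i$ has no planes with $\theta<a$, and $D_i[-1]$ has none with $\theta>b$. By (2), $\mu_{\bar A_i}\leq\mu_G$ on $\{\theta>b\}$. The form $\Re(e^{-i(a+b)/2}\Omega)$ is uniformly positive on the planes with $a\leq\theta\leq b$, and its integral over $L(\bar A_i)$ vanishes. Hence $\|\bar A_i\|\leq C\|G\|$.

It remains to pass to the limit. Fix a polarization and omit it from the notation. Suppose that $\mathrm b(A_q)\geq m$. Stalks are colimits from above in $t$. So there are finitely many germs of cohomology classes of $A$ over $q$ which, even after being lowered by some $\eps>0$, generate a module requiring $m$ generators. They come from some $A_{i_0}$ and extend to all nearby $q'$. Since $A$ is Lipschitz, the module they generate over $q'$ maps onto the lowered module over $q$. Thus $\mathrm b((\bar A_i)_{q'})\geq m$ for all $i\geq i_0$ and all $q'$ near $q$. Covering compact sets by such neighbourhoods, we obtain
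\[
\int\mathrm b(A_q)\,dq\leq\sup_i\int\mathrm b((\bar A_i)_q)\,dq .
\]
All bars here have length at most $N$, so each has two endpoints.
\end{proof}

\begin{proposition}\label{flat}
Let $\theta$ be the phase of $\omega$. For every frame and every $c$, the functor $\tau_{\theta\geq c}$ preserves the class $\cF$ of torsion objects of finite mass in this frame.
\end{proposition}

\begin{proof}
Inverse and direct images under a finite covering preserve $\cU(\theta\geq c)$, so truncation commutes with the inverse image. We may therefore assume that $M$ is a product of circles along the axes of the frame.

We use induction on $n$. For $n=0$ the truncation selects the bars in certain degrees. Let $M=M'\times S^1$, with the form $\omega'$ on $M'\times\R^{n-1}$. Put $y=q_n+\beta_np_n$ and $y'=p_n-\beta_nq_n$, and consider
\[
\Omega^\eps=(1-i\beta_n)^{-1}\,\omega'\wedge(dy+i\eps\,dy').
\]
This is a phase form for every complex $\eps$ with $\Re\eps>0$, and $\Omega^1=\omega$ by \eqref{rot}. Choose the phases $\theta^\eps$ continuously, with $\theta^1=\theta$. For a fixed plane $P$, the affine function $\eps\mapsto\Omega^\eps(P)$ has no zero in the right half-plane. So its argument varies by at most $\pi/2$ on the positive axis. Hence the class $\cU=\bigcap_{\eps>0}\cU(\theta^\eps\geq c)$ satisfies
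\[
\cU(\theta\geq c+\pi/2)\subset\cU\subset\cU(\theta\geq c).
\]
It suffices to prove that $\tau_{\cU}$ preserves $\cF$. Indeed, Lemma \ref{compare} then applies to $A=\tau_{\theta\geq c}G$, by \eqref{zero} and Lemma \ref{trunc}.

So let $G\in\cF$, $A=\tau_{\cU}G$ and $D=\cone(A\to G)$. These objects are Lipschitz and torsion. We bound the terms of $\|A\|$ whose last coordinate is $y$. The others are treated in the same way, by replacing $(y,y',\eps)$ with $(y',-y,1/\eps)$. After a shear we may assume $y=q_n$. We can add a constant to the phase $\theta'$ of $\omega'$ so that the following statements hold.

(i) If $dq_n\neq0$ on $P$, then $\theta^\eps(P)$ tends, as $\eps\to0$, to the value of $\theta'$ on the reduction of $P$.

(ii) On the product of a plane $P'$ with a sheet of $\one_v$, where $v$ is a piecewise linear function of $q_n$, one has $\theta^\eps\geq\theta'(P')-\pi/2$.

Denote restriction to $q_n=x$ by the subscript $x$. If $K\in\cU$, then by (i) and (C1) we have $K_x\in\cU(\theta'\geq c)$ for all but finitely many $x$. For the remaining $x$, the Lipschitz property exhibits $K_x$ as a colimit of objects $T_{-\eps_k}K_{x_k}$ with generic $x_k\to x$. Hence
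\[
A_x\in\cA(\theta'\geq c)\quad\text{for all }x.
\]

Next let $K'\in\cU(\theta'\geq c+\pi/2)$ be $N$-torsion, and let $D$ be $R$-Lipschitz. Pass to the universal cover of $S^1$ and put $v=-R|q_n-x|$. The inclusion $\iota$ of $\{q_n=x\}$ is non-characteristic for $D$. So by \ref{sheaves}
\[
\Hom(K',D_x)=\Hom(\iota_*K'[-1],D)=\Hom(K'\boxtimes\one_v,D),
\]
where $\boxtimes$ includes convolution in $t$. The object $K'\boxtimes\one_v$ is a retract of $K'\boxtimes\Q_{[v-N,v)}[1]$. The latter is the colimit of the objects $K'\boxtimes\Q_{[v-N,v_m)}[1]$, where the piecewise linear functions $v_m\geq v-N$ increase to $v$ and equal $v-N$ off a compact set. By (ii) the direct images of these objects on $M$ lie in $\cU$. Therefore the group above vanishes, that is,
\[
\cU(\theta'\geq c+\pi/2)\perp D_x .
\]

By Fubini's theorem $G_x$ has finite mass for almost all $x$. The induction hypothesis and Lemma \ref{compare}, applied on $M'$ to the triangle $A_x\to G_x\to D_x$, give $\|A_x\|\leq C\|G_x\|$. Integration over $x$ completes the proof.
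\end{proof}

\section{Special Lagrangian cycles}

\begin{notation}
In this section $M=\R^n/\Z^n$ and $n\geq2$. The \emph{degree} of an $n$-cycle in $X$ or $\hat X$ is its class in $H_n(M)=\Z$. A phase form $\Omega$ is \emph{admissible} if it is joined to $\omega$ by a continuous path of closed phase forms, all equal to $\omega$ off a fixed compact set. Its phase is chosen by continuity along the path. The integral of $\Omega$ over a cycle is the degree.

Let $\cG$ be the class of compactly supported objects that have finite mass in all frames. Let $\cE$ be the class of objects that have finite mass in all frames, vanish for $t\ll0$, and equal the constant sheaf $\Q$ for $t\gg0$. By Theorem \ref{structure}(4), $L(E)$ is a compact integral cycle, of degree $0$ if $E\in\cG$ and of degree $1$ if $E\in\cE$. We write $Z(E)$ for its projection to $X$.
\end{notation}

We shall often use the usual \emph{density bound}. Suppose that an integral current has no boundary in a small ball $B_r$ centred on its support, and that a bounded closed form is uniformly positive on its tangent planes there. Then its mass $m(r)$ in $B_r$ is at least $cr^n$, where $c>0$ depends only on $n$ and on the two bounds for the form. Indeed, Stokes' formula and the isoperimetric inequality give $m\leq C(m')^{n/(n-1)}$.

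\begin{lemma}\label{bounds}
Let $\Omega$ be admissible, let $I$ be a closed interval of length less than $\pi$, and let $S\subset\hat X$ be compact. Suppose that $E$ has finite mass, that $\partial L(E)=0$, and that the planes of $E$ off $S$ have phases in $I$.

{\rm(1)} If $E$ is $N$-torsion, then $\spt\mu_E$ lies in a compact set that depends only on $\Omega$, $I$, $S$, $N$, the frame and a bound for $\|E\|$.

{\rm(2)} If $E\in\cE$, $S=\emptyset$ and $I=[-\pi/4,\pi/4]$, then the mass of $\mu_E$, and also $|p|$ and the oscillation of $t$ on $\spt\mu_E$, are bounded in terms of $\Omega$.
\end{lemma}

\begin{proof}
(1) Apply the density bound to the projection of $L(E)$ to $X$. It shows that the values of $p_j$ on $\spt\mu_E$ are covered by a bounded number of disjoint closed intervals of bounded length. Take one of them that contains such a value and misses $p_j(S)$. It cuts out a nonzero Legendrian cycle $C$ with phases in $I$. Then $\int_C\Omega\neq0$, so $C$ has nonzero degree. On the other hand $\int_Cp_j\,dq_1\wedge\dots\wedge dq_n=0$, because on $C$ this form equals the exact form $\pm dt\wedge\bigwedge_{k\neq j}dq_k$. This bounds the position of the interval. So $|p|$ is bounded.

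Now the density bound applies uniformly in $\hat X$. Given a length $\ell$, the values of $t$ omit an interval of length $\ell$ at a bounded height above $S$, and another below $S$. If $\ell$ is large enough, no bar of $E^B_q$ crosses these gaps. The part of $L(E)$ beyond a gap then has degree zero. Its phases lie in $I$, so it is empty.

(2) The mass is bounded because $\int_{L(E)}\Re\Omega=1$. A gap in the values of $p_j$ or of $t$ would split $L(E)$ into two cycles of positive degree, which is impossible. The rest follows as in (1).
\end{proof}

\begin{proposition}\label{good}
If $\Omega$ is admissible, then all functors $\tau_{\theta\geq c}$ preserve $\cG$.
\end{proposition}

\begin{proof}
Let $G\in\cG$ be $N$-torsion, and put $A=\tau_{\theta\geq c}G$. It is Lipschitz and $N$-torsion.

First let $\Omega=\omega$. By Proposition \ref{flat}, $A$ has finite mass in all frames. By Theorem \ref{structure} it has no planes with $\theta<c$, and $\mu_A\leq\mu_G$ on $\{\theta>c\}$. Hence, for $f(t)=\min(e^{\delta|t|},m)$,
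\[
\int f\,d\mu_A-2\int f\,d\mu_G\leq\Big|\int_{L(A)}f\,\omega\Big|\leq C\delta\int f\,d\mu_A .
\]
For the second inequality, expand $\omega$ in the forms $dq_B$ and replace $f(t)$ by $f(t_B)$. The difference $t_B-t$ is bounded, and the two endpoints of a bar have opposite signs and are at most $N$ apart. Fix a small $\delta$ and let $m\to\infty$. We get $\int e^{\delta|t|}d\mu_A<\infty$, so $L(A)$ is closed. By Lemma \ref{bounds}(1) the endpoints of the $A^B_q$ are bounded. Since $A$ is torsion and Lipschitz, it has compact support.

Now suppose that the assertion holds for an admissible form with phase $\tilde\theta$, and that $|\theta-\tilde\theta|\leq\pi/4$. Then $A\in\cA(\tilde\theta\geq c-\pi/4)$, and the cone of $A\to G$ is orthogonal to $\cU(\tilde\theta\geq c+\pi/4)$. Lemma \ref{compare}, with $\cF=\cG$, shows that $A$ has finite mass in all frames. By Lemma \ref{bounds}(1) the objects $\bar A_i$ are supported in a common compact set. Hence so is $A$. Finitely many such steps lead from $\omega$ to $\Omega$.
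\end{proof}

Here is the obstacle problem that truncation solves.

\begin{corollary}\label{obstacle}
Let $\Omega$ be admissible and $c\in\R$. Let $E_0\to E_1$ be a map of objects of $\cE$ that is an isomorphism for $t\gg0$. Then it factors through an object $E\in\cE$ such that $\mu_E\leq\mu_{E_0}$ on $\{\theta<c\}$ and $\mu_E\leq\mu_{E_1}$ on $\{\theta>c\}$.
\end{corollary}

\begin{proof}
Let $G\in\cG$ be the cone of the map, with truncation triangle $\tau_{\theta\geq c}G\to G\to D$. Put $E=\fib(E_1\to D)$. Apply Theorem \ref{structure} to the triangles $E_0\to E\to\tau_{\theta\geq c}G$ and $D[-1]\to E\to E_1$.
\end{proof}

\begin{proposition}\label{exist}
For every admissible $\Omega$ there is $E\in\cE$ all of whose planes have phase $0$.
\end{proposition}

\begin{proof}
For $\omega$ take $\one_0$. Moving along the path in small steps, we may assume that some $E_1\in\cE$ has $|\theta|\leq\pi/4$. Apply Corollary \ref{obstacle} to $T_{-N}E_1\to E_1$, with $c=0$. The resulting $E$ also has $|\theta|\leq\pi/4$. By Lemma \ref{bounds}(2), the oscillation of $t$ on $\spt\mu_E$ is bounded independently of $N$. For large $N$ this set therefore misses one of the two obstacles, and then $\theta$ does not change sign on the planes of $E$. Since $\int_{L(E)}\Im\Omega=0$, we get $\theta=0$.
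\end{proof}

Call an integral cycle in $X$ \emph{special} if its tangent planes are Lagrangian and $\Omega>0$ on them. Equivalently, it is calibrated by $\Re\Omega$ for a suitable conformal multiple of the compatible metric \cite{HL}.

\begin{proposition}\label{continuous}
Let $\Omega$ be admissible and let $E,E_k\in\cE$. Suppose that $\theta=0$ on the planes of $E$ and $|\theta|\leq\eta_k$ on those of $E_k$, where $0<\eta_k\to0$. Then $Z(E_k)\to Z(E)$ in the flat topology. In particular, $Z(E)$ depends only on $\Omega$ and its phase.
\end{proposition}

\begin{proof}
By Lemma \ref{bounds}(2) and the compactness theorem we may assume that $Z(E_k)$ converges to a special cycle $Z'$ of degree one. Put $Z=Z(E)$.

The cycle $Z+Z'$ is area minimizing, so by Almgren's theorem \cite{Al2} its singular set has dimension at most $n-2$. Hence each connected component of its regular part is a cycle of positive degree. There are at most two components. By the constancy theorem, \emph{$Z$ and $Z'$ are the only special cycles of degree one supported in $\spt(Z+Z')$.} We shall join $Z$ to $Z'$ by a connected set of such cycles.

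Translate $E$ and $E_k$ so that the supports of their measures meet $\{t=0\}$. Fix $s_0$ large compared with the bounds of Lemma \ref{bounds}(2). Any object of $\cE$ maps to any sufficiently high translate of any other, through some $\one_m$, by a map that is the identity for $t\gg0$. Fix such a map $T_{s_0}E_k\to T_NE$, and put
\[
F_s=\fib(E\oplus T_sE_k\to T_NE)\in\cE,\qquad|s|\leq s_0 .
\]
Fix also such a map $T_{-N'}E\to F_{-s_0}$. Let $K_s$ be given by Corollary \ref{obstacle} for $T_{-N'}E\to F_s$ and $c=-\sqrt{\eta_k}$.

The object $K_s$ has no planes with $\theta<c$. On $\{\theta>c\}$ we have $\mu_{K_s}\leq\mu_E+\mu_{T_sE_k}$, because the planes of $T_NE[-1]$ have phase $-\pi$. Since $\int_{L(K_s)}\Im\Omega=0$, the planes with $\theta=c$ have mass $O(\sqrt{\eta_k})$. Lemma \ref{bounds}(2) applies to $K_s$.

The object $K_s$ maps to both $E$ and $T_sE_k$, so its infinite bars begin no later than theirs. Hence $\spt\mu_{K_{-s_0}}$ misses $\spt\mu_E$, and $Z(K_{-s_0})-Z(E_k)$ has mass $O(\sqrt{\eta_k})$. Likewise $Z(K_{s_0})-Z$ has mass $O(\sqrt{\eta_k})$.

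We claim that $L(K_s)$ is continuous in $s$. The cones $G_s$ of $T_{-N'}E\to F_s$ are $O(|s-s'|)$-interleaved, hence so are their truncations. By the stability theorem and the mass bound, the integrals over $L(K_s)$ of the forms $g(q_B)f(t_B)\,dq_B$ are continuous in $s$. For the polarizations of one frame these integrals determine a rectifiable Legendrian current. Indeed, every Lagrangian plane is a graph in one of these polarizations, and over almost every $q_B$ a point of the current is determined by $t_B$. The compactness theorem now proves the claim.

A subsequence of the paths $s\mapsto Z(K_s)$ converges, in the Hausdorff sense as $k\to\infty$, to a connected set of cycles containing $Z$ and $Z'$. By the estimates above its members are special, have degree one, and are supported in $\spt(Z+Z')$. Therefore $Z=Z'$.
\end{proof}

\subsection{Proof of Theorem \ref{cycles}}
For $n=1$ take the circles $p=\mathrm{const}$. Let $n\geq2$. By Moser's argument there is a compactly supported isotopy $\psi_s$ with $\psi_s^*((1-s)\kappa_0+s\kappa)=\kappa_0$. So $\Omega=\psi_1^*\omega$ is admissible, and we must find an $\Omega$-special cycle of degree one through a given point $x$.

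For $b\in\R^n$ the pull-back of $\Omega$ under $(q,p)\mapsto(q,p+b)$ is admissible. Apply Proposition \ref{exist} to it and translate the cycle back. This gives $\Omega$-special cycles $Z_b$ of degree one. By Proposition \ref{continuous} they depend continuously on $b$, and $Z_b=M\times\{b\}$ for $|b|\geq R$, with $R$ large. We may assume $|p(x)|<R$.

Suppose that no $Z_b$ passes through $x$. By continuity and the density bound, the cycles $Z_b$ with $|b|\leq R$ lie in a compact manifold with boundary $Y\subset X\setminus\{x\}$. So the sphere of cycles $\{Z_b:|b|=R\}$ is contractible in the space $\mathcal Z_n(Y)$ of integral cycles. Under Almgren's isomorphism $\pi_{n-1}\mathcal Z_n(Y)\simeq H_{2n-1}(Y)$ \cite{Al1}, this sphere corresponds to $M\times\{|p|=R\}$. That class is nonzero in $X\setminus\{x\}$, a contradiction. \qed

\section{Applications}

\subsection{Proof of Theorem \ref{koebe}}
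Let $S$ be the image under $\Phi$ of the closed ball of radius $1/2$. It is holomorphically convex. So there is a smooth plurisubharmonic function on $X=\C^n/\Z^n$ that vanishes near $S$ and is strictly plurisubharmonic outside a prescribed neighbourhood of $S$. Add a large multiple of it to a cut-off of $|\Phi^{-1}|^2$. This gives a strictly plurisubharmonic function $\rho$ on $X$ equal to $|\Phi^{-1}|^2$ near $S$.

Let $S\subset\{|p|<R\}$. Take a cut-off function $\chi(p)$ equal to $1$ for $|p|\leq R+1$. Take a smooth convex function $h$ that vanishes exactly on $(-\infty,R^2]$ and is eventually affine. For large $C$, a positive multiple $\kappa$ of $dd^c(\chi\rho+Ch(|p|^2))$ satisfies the hypothesis of Theorem \ref{cycles}. On the ball of radius $1/2$, the form $\Phi^*\kappa$ is a constant multiple of the Euclidean one.

Put $J=\det\Phi'$. Let $w$ maximize $|J(w)|(\frac12-|w|)^n$ on this ball, and put $r_0=\frac12(\frac12-|w|)$. Then $|J(w)|r_0^n\geq4^{-n}|J(0)|$, and $|J|\leq2^n|J(w)|$ on $B(w,r_0)$. By the Schwarz lemma, $|J-J(w)|\leq|J(w)|/2$ on $B(w,r)$, where $r=2^{-n-2}r_0$.

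Let $Z$ be a cycle through $\Phi(w)$ given by Theorem \ref{cycles}. Its preimage in $B(w,r)$ is Lagrangian for the Euclidean form. So the standard holomorphic volume form $\omega_0$ of $\C^n$ has modulus one on its unit tangent $n$-vectors, and $J\omega_0>0$ on them. Hence the constant form $\Re(J(w)\omega_0)/|J(w)|$ is at least $\sqrt3/2$ on them. By the density bound the preimage has mass at least $c_nr^n$. Since $\omega>0$ on all of $Z$,
\[
1=\int_Z\omega\geq\tfrac12|J(w)|\,c_nr^n\geq c_n'|J(0)|. \qquad\qed
\]

\subsection{Proof of the Main Theorem}
Let $F$ be an automorphism of $\C^n/\Z^n$, and write $F^*\omega=J\omega$. Every ball of radius $1/4$ in $\C^n$ projects injectively onto a Runge domain of the torus, and $F$ takes Runge domains to Runge domains. By Theorem \ref{koebe}, $|J|\leq4^nC_n$ everywhere. By Liouville's theorem $J$ is constant. It is the factor by which $F$ acts on $H_n((\C^*)^n;\Z)=\Z$, so $J=\pm1$. This proves (1).

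It follows that the flow of a complete holomorphic vector field on the torus preserves $\omega$. All such fields therefore lie in the Lie algebra of fields of divergence zero, which is closed and proper. So tori do not have the density property. Neither does $\C$, where complete fields are affine. All other connected affine homogeneous spaces have the algebraic density property by \cite{DDK,KK2}. This proves (2). \qed

\medskip
Applying Theorem \ref{koebe} to the maps $w\mapsto\Phi(Rw)$ gives one more consequence.

\begin{corollary}
No Runge domain in $(\C^*)^n$ is biholomorphic to $\C^n$.
\end{corollary}

\begin{remark}
For $n\geq2$ the Runge hypothesis in Theorem \ref{koebe} is necessary. For every $R>0$ the map $(w_1,w_2)\mapsto(Rw_1,\,iRw_1+w_2/3)$ embeds the unit ball into $\C^2/\Z^2$, and its Jacobian is $R/3$.
\end{remark}

\section{Appendix: The proof of Theorem \ref{structure}}

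For $n=0$ the theorem is immediate from \ref{bar}, so let $n\geq1$.

\begin{notation}\label{coord}
Fix a frame in which $E$ has finite mass, and one of its polarizations $B$. Replace $E$ by $E^B$, lift it to $\R^n$, and translate it in $t$ by a suitable diagonal quadratic function. It is now locally Lipschitz. By \ref{sheaves}(a), the barcodes for the $2^n$ polarizations become, up to translations and shifts, the partial Legendre transforms
\[
E^I_y=\pi_!\,T_{-\sum_{j\in I}p_jq_j}\big(E|_{q_j\text{ fixed for }j\notin I}\big),\qquad I\subset\{1,\dots,n\}.
\]
Here $y$ consists of the $p_j$ with $j\in I$ and the $q_j$ with $j\notin I$. The number of endpoints of $E^I_y$ is locally integrable in $y$.
\end{notation}

\begin{lemma}\label{rect}
There are countably many $C^2$ functions $u$ such that, for almost all $q$, every endpoint of $E_q$ is one of the values $u(q)$.
\end{lemma}

\begin{proof}
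Every endpoint of $E_q$ is a left endpoint of $\fib(E\to T_\eta E)_q$ for small rational $\eta>0$. So it suffices to treat left endpoints. Split almost all of $\R^n$ into countably many sets $S$ with the following property: for some $\gamma>0$, distinct endpoints of $E_q$, $q\in S$, are at least $\gamma$ apart, and the diameter of $S$ is very small compared with $\gamma$.

Take $q_0\in S$, a bar of $E_{q_0}$ of degree $k$, and a germ on this bar at height $\gamma/2$ above its left endpoint. The germ extends to a section $\sigma$ of $\cH=\cH^k(E)$ over the cone below it. Near $S$ the support of $\sigma$ has the form $\{t\geq w(q)\}$ with $w$ Lipschitz, and $w(q)$ is an endpoint of $E_q$ for $q\in S$. By the stability theorem all left endpoints over $S$ are obtained in this way.

Restrict $w$ to a line parallel to the $q_j$-axis. Suppose that $w-p_jq_j$ has minima in $m$ disjoint intervals, each strictly below the values at the ends of its interval. Cut $\sigma$ off near these minima, on lines $\ell_s=\{t-p_jq_j=s\}$ slightly above them. We get $m$ nonzero elements with disjoint supports in the persistence module $H^0_c(\ell_s;\cH)$. This module is a quotient of $H^k(E^{\{j\}}_y)$, since a line has cohomological dimension one. Hence $m\leq\mathrm b(E^{\{j\}}_y)$.

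Integration over $p_j$ bounds the positive variation of the slope of $w$ along the line. As the slope is bounded, this bounds its total variation. Integrating over the lines, we see that $\partial_j^2w$ is locally a finite measure. Thus $\Delta w$ is a measure. By the Calder\'on--Zygmund theory, $w$ coincides with $C^2$ functions off sets of arbitrarily small measure; see \cite{ABC}.
\end{proof}

The lemma applies to each polarization. So for almost all $y$, an endpoint of $E^I_y$ lies on a $C^2$ graph, whose $1$-jet attaches to it a point $(q,p,t)$. For $j\in I$, the derivative of the endpoint with respect to $p_j$ is $-q_j$. For $j\notin I$, its derivative with respect to $q_j$ is $p_j$. Let $\nu_I$ be the measure obtained by counting these points and integrating over $y$, and put $\nu=\sum_I\nu_I$. It is carried by a set $\Lambda$ covered by countably many $C^1$ Legendrian submanifolds.

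Next we cut $E$ off to a box in phase space. Given $a_j<b_j$ and $c_j<d_j$, put
\[
\psi(q)=\sum_j\max(c_jq_j,d_jq_j),\qquad F=E_{\prod[a_j,b_j]}*\one_\psi .
\]
The object $F$ is Lipschitz, with $p\in\prod[c_j,d_j]$ on its microsupport. Over $\prod(a_j,b_j)$ there is a map $F\to E$ whose cone has no microsupport with $p\in\prod(c_j,d_j)$ \cite[\S5.2]{KS}. For $q$ in this open box, $F_q$ is an iterated extension of the $3^n$ objects
\[
F_J=\pi_!\,T_{\psi(q-q')}\big(E|_{q'\in J}\big),\qquad J=\prod J_j,\quad J_j\in\big\{[a_j,q_j),\ \{q_j\},\ (q_j,b_j]\big\}.
\]
The term with $J=\{q\}$ is $E_q$.

\begin{lemma}\label{location}
For almost all $(a,b,c,d,q)$, each $F_J$ is a finite barcode. Each of its endpoints equals $t'+\psi(q-q')$, where $(q',p',t')$ is the point attached to an endpoint of some $E^I_y$, and the following holds. If $J_j=\{q_j\}$, then $j\notin I$ and $q_j'=q_j$. If $J_j=[a_j,q_j)$, then one of these cases occurs:
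\begin{gather*}
j\notin I,\ q_j'=a_j;\qquad j\notin I,\ q_j'=q_j,\ p_j'\geq d_j;\\
j\in I,\ p_j'=d_j,\ a_j\leq q_j'\leq q_j .
\end{gather*}
The symmetric statement holds if $J_j=(q_j,b_j]$.
\end{lemma}

\begin{proof}
The function $\psi(q-q')$ is affine on $J$. Compactly supported cohomology over an open interval is a direct summand of that over the line with the two ends removed. Applying this in each variable, we obtain $F_J$ from translates of objects $E^I_y$ by cones and retracts. Each coordinate of $y$ is one of the parameters. This proves everything except the inequalities.

Let $J_j=[a_j,q_j)$. When $d_j$ increases by $\delta$, the function $\psi(q-q')$ increases on $J$ by an amount between $0$ and $\delta(q_j-a_j)$. When $q_j$ increases by $\delta$, extension by zero maps $T_{-d_jq_j}F_J$ to its new value. The cone of this map comes from a half-open interval of length $\delta$, so it is $O(\delta)$-torsion by the Lipschitz property.

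Consider the set of parameters for which a given one of the countably many $C^2$ branches yields an endpoint $e$ of $F_J$, and distinct endpoints are at least $\gamma$ apart. At almost every point of this set the stability theorem gives
\[
0\leq\partial e/\partial d_j\leq q_j-a_j,\qquad\partial e/\partial q_j\geq d_j .
\]
If $j\in I$, the first derivative equals $q_j-q_j'$. If $j\notin I$ and $q_j'=q_j$, the second equals $p_j'$.
\end{proof}

Let $u$ be any $C^2$ function, and let $q_0$ be a point. Translate and subtract an affine function so that $q_0=0$, $u(0)=0$ and $du(0)=0$. Let $Q$ be the quadratic part of $u$ at $0$, and let $W$ be the microlocal stalk of $E_0$ at $t=0$, which may vanish. Let $E_r$ be the image of $E$ under $(q,t)\mapsto(q/r,t/r^2)$.

\begin{lemma}\label{blowup}
For almost all $q_0$ the following holds. For every $K\in\cC$ on $\R^n$, and on every bounded interval, the cohomology modules of $\langle K,E_r\rangle$ and $\langle K,\one_Q\otimes W\rangle$ are $o(1)$-interleaved as $r\to0$.
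\end{lemma}

\begin{proof}
Let $\nu'$ be the restriction of $\nu$ to the complement of the $1$-jet graph $j^1u$. The points of $\Lambda\setminus j^1u$ with $t=u(q)$ project to a null set of $q$, by Sard's theorem and the Legendrian condition. So by the density theorems of \cite[\S2.10]{Fe}, for almost all $q_0$,
\begin{equation}\label{small}
\nu'\{|q|\leq r,\ |t|\leq r\}=o(r^n).
\end{equation}
We may also assume that $q_0$ is a density point of the set of $q$ for which $E_q$ has microlocal stalk $W$ at $u(q)$ and no other endpoint within a fixed distance.

Choose $\rho\geq1$ so that $K$ is $\rho$-Lipschitz and the pairings in question involve only the region $U=\{|q|<\rho,\ |t|<\rho\}$. Fix $\lambda\gg\rho$, and then $\lambda'\gg\lambda(1+\|Q\|)$. Take
\[
-a_j,\ b_j\in[\lambda r,2\lambda r],\qquad -c_j,\ d_j\in[\lambda'r,2\lambda'r],\qquad|q_j|\leq\lambda r/2 .
\]
Consider an endpoint of some $F_J$, $J\neq\{q\}$, of absolute value at most $\lambda\lambda'r^2/4$. Its point $(q',p',t')$ from Lemma \ref{location} has $q'=O(r)$ and $t'=O(r^2)$. It does not lie on $j^1u$. Otherwise $c_j<p_j'<d_j$ for all $j$, so some $q_j'$ equals $a_j$ or $b_j$, and then $t'+\psi(q-q')>\lambda\lambda'r^2/4$. By \eqref{small}, the number of such endpoints, averaged over the parameters, tends to zero.

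We can therefore choose $a,b,c,d$ so that, after rescaling, $F$ has the following properties. It is $2\sqrt n\lambda'$-Lipschitz. For all $q$ in the cube $|q_j|\leq\lambda/2$ outside a set of measure $o(1)$, the only possible endpoint of $F_q$ in $|t|\leq\lambda\lambda'/4$ is $u(rq)/r^2=Q(q)+o(1)$, and the microlocal stalk there is $W$. Call such $q$ good.

The pairing of $K$ with $\cone(F\to E_r)$ is constant in $s$, because the two microsupports have disjoint ranges of $p$. It is also torsion, so it vanishes. Thus we may replace $E_r$ by $F$.

Take a good $q_*$ with $|q_*|\leq1$, and let $W_\pm$ be the stalks of $F$ at $(q_*,\pm\lambda\lambda'/4)$. Then $\fib(W_+\to W_-)\simeq W$. Since $\lambda\gg\rho$, the Lipschitz property gives maps $W_+\to F\to W_-$ near $\bar U$, where $W_\pm$ are viewed as constant sheaves. Over a good $q$, the first map is an isomorphism above the endpoint and the second is an isomorphism below it. To see this, apply the two-out-of-six property to a descending chain of four points lying alternately over $q_*$ and $q$.

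Put $F'=\fib(F\to W_-)$. Constant sheaves pair to zero with $K$, so we may replace $F$ by $F'$. Consider the maps
\[
F'\longrightarrow F'_{\{t\geq Q\}}\longleftarrow W_{\{t\geq Q\}}=\one_Q\otimes W .
\]
The good points are $o(1)$-dense. So, by the Lipschitz property, lowering $t$ by a suitable $\eps=o(1)$ kills the stalk cohomology of both cones at every point of $U$. Each $K_q$ is a finite barcode. By the Leray spectral sequence over $\R^n$, lowering by $2(n+1)\eps$ kills the cohomology of the pairings of $K$ with these cones.
\end{proof}

\subsection{Proof of (1), (2) and (3)}
Let $h=\eta\max(1-|q|^2,0)^3$ with small $\eta>0$. We use \eqref{lens} for two pairs $(v_1,v_2)$, and evaluate it on $\one_Q$. The \emph{upper lens} $(Q,Q+h)$ gives $\Q$ for $-\eta<s<0$. The \emph{lower lens} $(Q-h,Q)$ gives $\Q[-n]$ for $0<s<\eta$. In particular the limits in Lemma \ref{blowup} determine $W$.

At almost every point, $\Lambda$ is a graph $j^1u$ in one of the polarizations of the frame. If $P$ is its tangent plane, graded as that of $\one_u[d]$, put $m_E(P)=\dim H^{-d}(W)$. Suppose that it is also a graph in a second polarization, of any frame in which $E$ has finite mass. The two families $E_r$ differ by a fixed shear and by quadratic translations, and by (C3) these can be moved to the test object $K$. So the two models $\one_Q\otimes W$ correspond under this shear. Thus $m_E$ does not depend on the polarization. The same argument applies to the graphs that Lemma \ref{rect} provides for any other frame. This proves (1). Statement (2) follows from the exactness of microlocal stalks of barcodes.

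To prove (3), let $m_E(P)>0$, so that the model contains $\one_Q[d]$. We scale the lenses back by $r$. For small $\eta$ and $r$, the sheets of $\one_{v_1}[d]$ and $\one_{v_2}[d]$ over the lens are close to $P$.

Suppose that $\cU(\theta\geq c)\perp E$ and $\theta(P)>c+\pi$. For the upper lens, $\Q_{[v_1,v_2)}[d]$ lies in $\cU(\theta\geq c)$. By (C3) the cohomology of \eqref{lens} in degree $-d$ vanishes. This contradicts Lemma \ref{blowup}.

Suppose that $E\in\cA(\theta\geq c)$ and $\theta(P)<c$. Use the lower lens, and first replace $E$ by an object $K\in\cU(\theta\geq c)$. After a small generic translation of the lens in $(q,p)$, the object \eqref{lens} is a finite torsion barcode. Its endpoints come from the intersections, over the lens, of the microsupport of $K$ with the graphs of $dv_2$ and $dv_1$. For $dv_1$ the degree is raised by one. By \eqref{index} all these endpoints have degree at most $n-d$. So all bars have degree less than $n-d$. Hence the cohomology of \eqref{lens} in degree $n-d$ vanishes, and by the Lipschitz property it does so without the translation. Passing to filtered colimits, it vanishes for $E$. This again contradicts Lemma \ref{blowup}. \qed

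\subsection{Proof of (4)}
We return to the torus. Put $L=L(E)$ and $T=\partial L$. The current $T$ annihilates exact forms and the multiples of $dt-p\,dq$ and of $\kappa_0$.

Let $f(t)$ be a bounded smooth Lipschitz function. Let $g(q)$ be the sum of its values at the endpoints of $E^B_q$, with signs given by the degrees. By the stability theorem,
\[
|g(q)-g(q')|\leq C|q-q'|\,\big(\mathrm b(E^B_q)+\mathrm b(E^B_{q'})\big).
\]
So $g\in W^{1,1}$ \cite{Ha}, and its gradient is computed term by term. Integrating by parts, and approximating polynomials by such functions $f$, we obtain
\begin{equation}\label{front}
T\Big(t_B^l\,e^{ik\cdot q_B}\bigwedge_{i\neq j}d(q_B)_i\Big)=0
\end{equation}
for all $j$, all $l\geq0$ and all characters $e^{ik\cdot q}$ of $M$. Rational orthonormal bases are dense, so by continuity \eqref{front} holds for all symmetric $B$.

Fix $k\neq0$. We claim that $T(t^me^{ik\cdot q}\alpha)=0$ for all $m\geq0$ and all $(n-1)$-forms $\alpha$ on $X$ with coefficients depending only on $p$. Assume this for exponents less than $m$, and put $S(\cdot)=T(t^m\,\cdot)$. On forms of frequency $k$ in $q$, the functional $S$ annihilates exact forms, and it does not change when $t$ is replaced by $t_B$. So our hypotheses are invariant under shears.

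Choose linear coordinates with $k\cdot q=q_1$. Put $e=e^{iq_1}$ and, if $n\geq2$, $\gamma=dq_3\wedge\dots\wedge dq_n$. By \eqref{front}, $S(e\,dq_2\wedge\gamma)=0$. Differentiating \eqref{front} in the direction $B_{12}=B_{21}$ gives
\[
S(ie\,p_2\,dq_2\wedge\gamma)+S(e\,dp_1\wedge\gamma)=0 .
\]
In the first term replace $p_2\,dq_2$ by $dt-p_1\,dq_1$. The contribution of $dt$ is a multiple of $T(t^{m+1}e\,dq_1\wedge\gamma)$, which vanishes by \eqref{front}. What remains of that term is $-S(p_1\,de\wedge\gamma)=S(e\,dp_1\wedge\gamma)$. Hence $S(e\,dp_1\wedge\gamma)=0$.

Now apply shears and linear changes in the variables $(q_j,p_j)$, $j\geq2$. The images of $dq_2\wedge\gamma$ and of $\gamma$ span the primitive constant forms of degrees $n-1$ and $n-2$ in these variables. Also $S(e\alpha)=0$ if $\alpha$ is a constant form divisible by $dq_1$ or by $\kappa_0$. By the Lefschetz decomposition, $S(e\alpha)=0$ for every constant $\alpha$. For $n=1$ this is \eqref{front} itself. Finally, an arbitrary shear multiplies $e$ by $e^{iBk\cdot p}$, and $Bk$ is an arbitrary vector. Fourier inversion in $p$ proves the claim.

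By the exponential moment, the Fourier transform of $T$ in $t$ is analytic in a strip. So the claim shows that all Fourier modes of $T$ with $k\neq0$ vanish. Thus $T$ is invariant under the translations $\sigma_v$ of $M$.

It remains to use integrality. The current $\sigma_vL-L$ is an integer rectifiable cycle of finite mass. By the homotopy formula it equals $\partial H_v+v\wedge T$, where $H_v$ is integer rectifiable of finite mass. Let $\varphi:\hat X\to\R^{n+1}$ be a smooth map with compact support. Then $\varphi_*(v\wedge T)$ is the boundary of a unique compactly supported $(n+1)$-current, and this current is an integer-valued $L^1$ function. It depends linearly on $v\in\R^n$, so it is zero. Every test $n$-form is a sum of pull-backs under such maps $\varphi$. Hence $v\wedge T=0$ for all $v\in\R^n$. As $T$ has dimension $n-1$, it follows that $T=0$. \qed

\end{document}
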